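\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\A{\mathbb{A}}\def\Qb{\overline{\Q}}\def\cG{\mathcal{G}}\def\cU{\mathcal{U}}
\def\cO{\mathcal{O}}\def\fM{\mathfrak{M}}\def\fc{\mathfrak{c}}\def\fq{\mathfrak{q}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Reg}{Reg}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\hgt}{ht}
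\DeclareMathOperator{\Nm}{N}\DeclareMathOperator*{\Res}{Res}
\numberwithin{equation}{section}

\begin{document}

\title[Non-critical values of $p$-adic zeta functions]{Non-critical values of the $p$-adic zeta functions for non-commutative $p$-adic Lie extensions of totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $p$-adic zeta function of a totally real $p$-adic Lie extension is characterised by an interpolation formula at the positive powers of the cyclotomic character. We extend this formula to all negative powers, for permutation representations and more generally for representations induced from quadratic characters. The new formula involves the complex and $p$-adic regulators on higher $K$-groups. We prove it after multiplication by the $p$-adic regulator of units, so that Leopoldt's conjecture for a totally real field implies the $p$-adic Beilinson conjecture for that field in every weight. The proof computes the complex and $p$-adic residues of the zeta function of a light cone on one and the same cycle. As an application we obtain cases of the equivariant Tamagawa number conjecture for non-critical Tate motives.
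\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The non-commutative Iwasawa main conjecture asks for an element of a Whitehead group which is a characteristic element of an arithmetic complex and which interpolates special values of Artin $L$-functions. Let $p$ be an odd prime, $F$ a totally real number field and $F_\infty/F$ a totally real $p$-adic Lie extension with group $G$, subject to the usual conditions of Section~\ref{ssc:iwa}. Hara \cite[Theorem~3.1]{H} constructed such an element $\xi_{F_\infty/F}$ when $G$ is the product of $\Z_p$ and a finite group of exponent $p$. The restriction on $G$ was removed by Ritter and Weiss \cite{RW} and by Kakde \cite{Ka}. Later work concerns the hypothesis $\mu=0$ \cite{JN} and uniqueness \cite{RW2}. In all of these theorems the interpolation property is
\begin{equation}\label{eq:crit}
 \xi_{F_\infty/F}(\rho\kappa^r)=L_\Sigma(1-r,\rho)\qquad\text{for } r>0,\ (p-1)\mid r .
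\end{equation}

The element $\xi_{F_\infty/F}$ can equally be evaluated at $r<0$. The point $s=1-r$ is then non-critical, and the conjectures of Fukaya and Kato \cite{FK} lead one to expect that \eqref{eq:crit} persists, corrected by the ratio of a $p$-adic regulator $R_p$ and a complex regulator $R_\infty$. In this article we strengthen the theorem of Hara, Ritter--Weiss and Kakde in this direction. Write $\Reg_p(K)$ for the $p$-adic regulator of the units of $K$.

\begin{thm}[$=$ Theorem~\ref{thm:main}]
The $p$-adic zeta function $\xi_{F_\infty/F}$, which satisfies the main conjecture and \eqref{eq:crit}, has the following further property. Let $r<0$ be an integer. Let $\psi=\bigoplus_i\Ind_{K_i}^F\eta_i$, where the $K_i$ are totally real and $\eta_i^2=1$, and suppose that $\psi\kappa^r$ factors through $G$. Then
\[
 \prod_i\Reg_p(K_i)\cdot\Bigl(\xi_{F_\infty/F}(\psi\kappa^r)-
 \frac{L_\Sigma(1-r,\psi)}{R_\infty(1-r,\psi)}\,R_p(1-r,\psi)\Bigr)=0 .
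\]
\end{thm}

The existence of $\xi_{F_\infty/F}$ is quoted from \cite{Ka,RW}; what is new is the formula. The vanishing of the bracket is the $p$-adic Beilinson conjecture of Besser, Buckingham, de Jeu and Roblot \cite{BBJR}, a $p$-adic analogue of Borel's theorem \cite{Bo2}. To our knowledge it had been proved only for characters abelian over $\Q$, where it rests on Coleman's formula \cite{Cole}. The corresponding statement at $r=0$ is Colmez's residue formula \cite{Colm}. The recent work of Atsuta \cite{At} on positive integers treats the critical values, which have the opposite parity.

The theorem falls short of the full conjecture in two respects. We cannot remove the factors $\Reg_p(K_i)$, whose non-vanishing is Leopoldt's conjecture. We also do not treat irrational characters, for which even the algebraicity of $L_\Sigma/R_\infty$ is open in general. Corollary~\ref{cor:uncond} gives non-abelian cases in which no unproved hypothesis remains.

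Hara deduced from his theorem the equivariant Tamagawa number conjecture for certain critical Tate motives. We obtain a non-critical counterpart.

\begin{cor}[see Corollary~\ref{cor:etnc}]
Let $F'/F$ be a Galois extension of totally real number fields whose group is trivial or a symmetric group, and let $n\ge3$ be odd. Suppose that $\Reg_p(F')$ and the $p$-adic zeta value of $F'$ at $n$ are non-zero, and that the main conjecture holds for $F'(\mu_{p^\infty})^+/F$. Then the $p$-part of the equivariant Tamagawa number conjecture holds for $\Q(n)_{F'/F}$.
\end{cor}

We now describe the idea of the proof. Put $n=1-r$. Take a quadratic form $Q$ over a totally real field $F$, with discriminant character $\eta$ and signature $(1,2n-1)$ at every real place. Counting orbits of lattice points in its light cone gives a Dirichlet series of the kind studied by Siegel \cite{Si}, which is essentially $\zeta_F(s-n+1)L(s,\eta)$. Its residue at $s=n$ is the volume of a cycle. We cut the light cone into simplicial cones, following Shintani \cite{Sh} and Cassou-Nogu\`es \cite{CN}, and show that the $p$-adic residue is the $p$-adic volume of the same cycle. The model for this step is \cite{Colm}. The cusps are a new obstacle, because $Q$ vanishes on some of the edges; we deal with them by an operator built from the Levi subgroup of each cusp. Finally both volumes are expressed through regulators, by means of Goncharov's description \cite{Go} of hyperbolic volume and Huber and Kings' description \cite{HK} of the $p$-adic regulator.

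Section~\ref{sc:review} reviews zeta functions and regulators. Section~\ref{sc:main} states the main theorem, reduces it to a formula for a single character and gives the applications. Section~\ref{sc:cone} introduces the light cone, and Section~\ref{sc:prelim} treats the zeta functions of simplicial cones. The cycle is constructed in Section~\ref{sc:cycle}. The residues are calculated in Section~\ref{sc:res} and translated into regulators in Section~\ref{sc:trans}.

\subsection*{Notation}
The prime $p$ is odd. We fix embeddings of $\Qb$ into $\C_\infty=\C$ and $\C_p$, and $*$ stands for either $\infty$ or $p$. The $p$-adic cyclotomic character is $\kappa=\omega\langle\kappa\rangle$, with $\omega$ the Teichm\"uller character. The absolute norm is $\Nm$. A subscript on an $L$-function indicates the primes whose Euler factors are removed.

\section{Reviews of zeta functions and regulators}\label{sc:review}

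\subsection{The $p$-adic zeta function}\label{ssc:iwa}
Let $F_\infty/F$ be a totally real $p$-adic Lie extension with group $G$. As in \cite{H} we assume:
\begin{enumerate}[$(F_\infty\text{-}1)$]
\item $F_\infty$ contains the cyclotomic $\Z_p$-extension of $F$;
\item $F_\infty/F$ is unramified outside a finite set $\Sigma$ of primes;
\item there is a finite subextension $F'$ such that $F_\infty/F'$ is pro-$p$ and the cyclotomic $\mu$-invariant of $F'(\mu_p)$ vanishes.
\end{enumerate}
Let $S\subset\Lambda(G)$ be the canonical Ore set of \cite{CFKSV}, and let $C_{F_\infty/F}$ be the Pontryagin dual of $R\Gamma_{\text{\'et}}(\cO_{F_\infty}[1/\Sigma],\Q_p/\Z_p)$. We write $\partial\colon K_1(\Lambda(G)_S)\to K_0(\Lambda(G),\Lambda(G)_S)$ for the connecting homomorphism.

\begin{thm}[Kakde \cite{Ka}, Ritter--Weiss \cite{RW}]\label{thm:KRW}
There is $\xi_{F_\infty/F}\in K_1(\Lambda(G)_S)$ such that $\partial(\xi_{F_\infty/F})=-[C_{F_\infty/F}]$ and \eqref{eq:crit} holds for every Artin representation $\rho$ of $G$.
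\end{thm}

Let $L_{p,\Sigma}(s,\rho)$ be the $p$-adic $L$-function of a totally even Artin representation, normalised by $L_{p,\Sigma}(1-k,\rho)=L_\Sigma(1-k,\rho\omega^{-k})$ for $k\ge2$. It is multiplicative in $\rho$ and invariant under induction. If $\rho$ has degree one, it is analytic on $\Z_p$, apart from at most a simple pole at $s=1$ when $\rho$ is trivial \cite{CN,DR}. For $\rho$ factoring through $G$ we have
\begin{equation}\label{eq:eval}
 \xi_{F_\infty/F}(\rho\langle\kappa\rangle^{1-s})=L_{p,\Sigma}(s,\rho)\qquad(s\in\Z_p).
\end{equation}
Indeed both sides are quotients of Iwasawa functions, and they agree at infinitely many points by \eqref{eq:crit}.

Let $\sigma_1,\dots,\sigma_d$ be the embeddings of $F$ into $\Qb$, and let $u_1,\dots,u_{d-1}$ be a basis of the totally positive units. Put $\Reg_*(F)=\det(\log_*\sigma_i(u_j))_{i,j<d}$. The class number formula and Colmez's theorem \cite{Colm} say that there is one number $h_\Sigma\in\Qb^\times$ with
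\begin{equation}\label{eq:colmez}
 \Res_{s=1}L_\Sigma(s,1)=h_\Sigma\Reg_\infty(F),\qquad
 \Res_{s=1}L_{p,\Sigma}(s,1)=h_\Sigma\Reg_p(F).
\end{equation}

\subsection{Higher regulators}\label{ssc:reg}
For a real or $p$-adic Lie group, differentiation of smooth or locally analytic cochains at the identity gives a functorial ring homomorphism $D$ from group cohomology to Lie algebra cohomology. In the real case it is the van Est isomorphism followed by $H^\bullet(\mathfrak g,\mathfrak k)\to H^\bullet(\mathfrak g)$. For a compact $p$-adic group it is Lazard's isomorphism onto the invariant classes \cite{La,HK}.

Let $n\ge2$, and let $\pi_n\in H^{2n-1}(\mathfrak{gl}_m,\Q)$ be the primitive class given by the alternation of $\Tr(X_1\cdots X_{2n-1})$. For $k/\Q_p$ finite there are unique classes $b_\infty\in H^{2n-1}(\GL_m(\C),\C)$ and $b_p\in H^{2n-1}(\GL_m(\cO_k),k)$, continuous and locally analytic respectively, with
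\[
 Db_\infty=\tfrac12\bigl(\pi_n+(-1)^{n-1}\overline{\pi}_n\bigr),\qquad Db_p=\pi_n .
\]
They are additive for block sums. Rational $K$-theory is the space of indecomposables in the homology of $\GL$, so they define regulators
\[
 r_\infty\colon K_{2n-1}(\C)_\Q\to\C,\qquad r_p\colon K_{2n-1}(\cO_k)_\Q\to k .
\]
Up to non-zero constants depending only on $n$, the first is Beilinson's regulator \cite{Bu}, and the second is the Bloch--Kato logarithm of Soul\'e's regulator \cite{HK}. For a number field $E$ we have $K_{2n-1}(E)_\Q=K_{2n-1}(\cO_E)_\Q$, so there are maps
\begin{equation}\label{eq:regmap}
 (r_*\circ\sigma)_\sigma\colon K_{2n-1}(E)_\Q\longrightarrow \C_*^{\Hom(E,\Qb)} .
\end{equation}

Let $\psi$ be a representation of $\Gal(E/F)$ over $\Q$ on which every complex conjugation acts by $(-1)^{n-1}$. Apply $\Hom_{\Gal(E/F)}(\psi,-)$ to \eqref{eq:regmap}. By Borel \cite{Bo1,Bo2} source and target then have the same dimension. Let $R_*(n,\psi)$ be the determinant with respect to rational bases; by the same theorem $R_\infty(n,\psi)\ne0$. The pair $(R_\infty,R_p)$ is well defined up to a common rational factor. In this sense it is multiplicative in $\psi$ and invariant under inflation and induction.

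\section{The main theorem and its application}\label{sc:main}

\subsection{The main theorem}

\begin{thm}[Main theorem]\label{thm:main}
Let $F_\infty/F$ satisfy $(F_\infty\text{-}1)$--$(F_\infty\text{-}3)$, and let $\xi_{F_\infty/F}$ be as in Theorem~\ref{thm:KRW}. Let $r<0$ be an integer. Let $K_i/F$ be finitely many totally real finite extensions, $\eta_i$ a character of $\Gal(\Qb/K_i)$ with $\eta_i^2=1$, and $\psi=\bigoplus_i\Ind_{K_i}^F\eta_i$. Suppose that $\psi\kappa^r$ factors through $G$. Then $L_\Sigma(1-r,\psi)/R_\infty(1-r,\psi)$ is algebraic, and the equality
\begin{equation}\label{eq:main}
 \xi_{F_\infty/F}(\psi\kappa^r)=\frac{L_\Sigma(1-r,\psi)}{R_\infty(1-r,\psi)}\,R_p(1-r,\psi)
\end{equation}
holds after multiplication by $\prod_i\Reg_p(K_i)$. In particular \eqref{eq:main} holds if the $K_i$ satisfy Leopoldt's conjecture at $p$.
\end{thm}

It is a consequence of the next statement, which involves no $\mu$-invariant.

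\begin{thm}\label{thm:core}
Let $F$ be any totally real number field, $n\ge2$, and $\eta$ a character of $\Gal(\Qb/F)$ with $\eta^2=1$ taking the value $(-1)^{n-1}$ on every complex conjugation. Let $\Sigma$ be a finite set of primes containing those above $p$. Then $L_\Sigma(n,\eta)/R_\infty(n,\eta)\in\Qb^\times$ and
\[
 \Reg_p(F)\,L_{p,\Sigma}(n,\eta\omega^{1-n})
 =\Reg_p(F)\,\frac{L_\Sigma(n,\eta)}{R_\infty(n,\eta)}\,R_p(n,\eta).
\]
\end{thm}

The algebraicity is Borel's theorem, which the proof recovers. The statement is independent of $\Sigma$, since adding a prime $\mathfrak l\nmid p$ multiplies both $L$-values by $1-\eta(\mathfrak l)\Nm\mathfrak l^{-n}$.

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:core}]
Put $n=1-r$. Then $\psi\omega^{1-n}$ is an Artin representation of $G$. It is totally even, so each $\eta_i$ has the parity required in Theorem~\ref{thm:core}. By \eqref{eq:eval},
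\[
 \xi_{F_\infty/F}(\psi\kappa^r)=L_{p,\Sigma}(n,\psi\omega^{1-n})=\prod_iL_{p,\Sigma}(n,\eta_i\omega^{1-n}).
\]
Apply Theorem~\ref{thm:core} over each $K_i$ and multiply.
\end{proof}

\begin{cor}\label{cor:uncond}
The following hold unconditionally.
\begin{enumerate}[\upshape(1)]
\item The formula of Theorem~\ref{thm:core} holds without the factor $\Reg_p(F)$ whenever $F$ is abelian over $\Q$, for every $\eta$ of the required parity.
\item Let $l$ be a prime with $l\equiv1\bmod p$ and $l\not\equiv1\bmod p^2$. Let $F_\infty$ be the maximal pro-$p$ extension of $\Q$ unramified outside $\{p,l\}$. Then \eqref{eq:main} holds for every Artin representation $\psi$ of $G$ defined over $\Q$ and every $r<0$ divisible by $p-1$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Brumer's theorem \cite{Br}. In (2), the set $\{l\}$ is primitive in the sense of \cite{MN}. Hence $G$ is the non-abelian Lie group $\Z_p\rtimes\Z_p$ and every finite layer $K$ is $p$-rational \cite{MN}. Thus $\Reg_p(K)\neq0$, and the $p$-ramified Iwasawa module over the cyclotomic $\Z_p$-extension of $K$ is zero. By Wiles' theorem \cite{Wi} the $p$-adic zeta function of $K$ does not vanish at $1-r$. So \eqref{eq:main} holds for permutation representations, with both sides non-zero. Every rational representation of a finite $p$-group is a difference of permutation representations \cite{Se}, and we may divide.
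\end{proof}

\subsection{Application to non-critical Tate motives}

\begin{cor}\label{cor:etnc}
Let $F'/F$ be a Galois extension of totally real number fields and $n\ge3$ an odd integer. Suppose that
\begin{enumerate}[\upshape(i)]
\item every character of $\Gal(F'/F)$ is an integral combination of characters induced from characters of order at most two;
\item $\Reg_p(F')\ne0$, and the value $L_p(n,\omega^{1-n})$ for the field $F'$ is non-zero;
\item the main conjecture holds for $F'(\mu_{p^\infty})^+/F$.
\end{enumerate}
Then the $p$-part of the equivariant Tamagawa number conjecture holds for $\Q(n)_{F'/F}=h^0(\mathrm{Spec}\,F')(n)$ with coefficients in $\Z[\Gal(F'/F)]$.
\end{cor}

Condition (i) holds for symmetric groups. Condition (iii) holds under $(F_\infty\text{-}3)$, and unconditionally if $\Gal(F'/F)$ has abelian Sylow $p$-subgroups \cite{JN}. For $F'=F$ only (ii) remains, and the conclusion is the $p$-part of the Bloch--Kato conjecture for $\zeta_F(n)$.

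\begin{proof}
Nickel \cite{Ni} proved that the conclusion follows from three statements: condition (iii); Schneider's conjecture for $(F',p,n)$, that is, the injectivity of the $p$-adic regulator on $K_{2n-1}(F')\otimes\Q_p$; and the $p$-adic Beilinson conjecture at $n$ for all characters of $\Gal(F'/F)$.

By (ii) and Theorem~\ref{thm:core} for $F'$, the map \eqref{eq:regmap} for $E=F'$ and $*=p$ has non-zero determinant. This gives Schneider's conjecture. It also gives $R_p(n,\psi)\ne0$ for all rational representations $\psi$ of $\Gal(F'/F)$, and for the trivial character over $\Q$. Leopoldt's conjecture passes to subfields, so Theorem~\ref{thm:core} and (i) give
\[
 L_{p,\Sigma}(n,\psi\omega^{1-n})/R_p(n,\psi)=L_\Sigma(n,\psi)/R_\infty(n,\psi)
\]
for all $\psi$. Passing to the regulators of \cite{Ni} can only introduce a factor $c^{[F:\Q]\dim\psi}$, where $c$ depends on $n$ and $p$ alone. The conjecture is known for the trivial character over $\Q$ \cite{Cole,BBJR}, and comparison with Theorem~\ref{thm:core} gives $c=1$.
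\end{proof}

The rest of the article proves Theorem~\ref{thm:core}. We fix $F$, $n$ and $\eta$ as there, and put $d=[F:\Q]$ and $N=2nd$.

\section{The zeta function of the light cone}\label{sc:cone}

\subsection{The cone and its groups}
Choose a totally positive $\delta\in\cO_F$ such that $\eta$ cuts out $E=F(\sqrt{(-1)^{n-1}\delta})$. On $V=F^{2n}$ put
\[
 Q(x)=x_0^2-x_1^2-\dots-x_{2n-2}^2-\delta x_{2n-1}^2,\qquad P(x)=\Nm Q(x),
\]
and let $B$ be the symmetric bilinear form with $B(x,x)=Q(x)$. We regard $V$ as a $\Q$-space of dimension $N$, on which $P$ is a form of degree $2d$. Determinants and Lebesgue measure refer to a fixed $\Q$-basis. Put $M=\cO_F^{2n}$, $a=(1,0,\dots,0)$ and
\[
 \Omega=\{x\in V\otimes\R\mid Q(x)\text{ and }x_0\text{ are totally positive}\}.
\]
For $x,y\in\overline\Omega$ the value $B(x,y)$ is totally non-negative. The linear form $\lambda(x)=\Tr_{F/\Q}(x_0)/d$ is positive on $\overline\Omega\setminus\{0\}$.

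Choose coordinates $(\lambda,x')\colon V\otimes\Q_p\cong\Q_p\times\Q_p^{N-1}$ in which $a=(1,0)$, and scale $x'$ so that $P(1,x')\in1+p\Z_p[x']$. Call a vector $v$ \emph{good} if $\lambda(v)\ne0$ and $x'(v)/\lambda(v)\in p\Z_p^{N-1}$. Fix a positive multiple $f$ of $4p\Nm\delta$ such that $\fM=fM\otimes\Z_p$ lies in $p^2\Z_p^N$ in these coordinates. Fix also a prime $\ell\equiv1\bmod f$.

Let $\mathbf G=\mathrm{Res}_{F/\Q}(\mathbb G_m\times\SO(V))$, where $g=(\beta,g_1)$ acts on $V$ as $\beta g_1$. Then $P(gx)=\nu(g)P(x)$ and $\det g=\nu(g)^n$, with $\nu(g)=\Nm\beta^2$. Fix a compact open subgroup $\cU\subset\mathbf G(\Q_p)$ which preserves $a+\fM$ and acts by matrices congruent to $1$ modulo $p^2$. It preserves the set of good vectors. Let $\cG$ be the group of $(\beta,g_1)\in\mathbf G(\Q)\cap\cU$ such that $\beta$ is totally positive, $g_1\Omega=\Omega$, and $\beta g_1$ preserves $M\otimes\Z_\ell$ and is trivial on $M/\ell M$. It acts faithfully on $V$.

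Let $\Gamma_1\subset\cG$ be the image of a congruence subgroup of $\Spin(V)$, so small that $\Gamma_1$ is neat and preserves $a+fM$. Let $U\subset\cG$ be a group of units congruent to $1$ modulo $f$, of finite index in $\cO_F^\times$. The group $\Gamma=U\times\Gamma_1$ acts freely on $\Omega$. Put
\[
 Z(s)=\sum_{x\in\Gamma\backslash((a+fM)\cap\Omega)}P(x)^{-s}.
\]

\subsection{Calculation of $Z(s)$}

\begin{lem}\label{lem:siegel}
There is $c_0\in\Q^\times$ such that
\[
 Z(s)=c_0\sum_\chi L_f(s-n+1,\chi)L_f(s,\chi\eta),
\]
where $\chi$ runs over the narrow ray class characters of $F$ modulo $2f$.
\end{lem}

\begin{proof}
This is a form of Siegel's mass formula. For totally positive $\mu\in F$, let $A(\mu)$ be the number of $\Gamma_1$-orbits of $x\in(a+fM)\cap\Omega$ with $Q(x)=\mu$. The quadric $Q=\mu$ has rational points in $\Omega$, because $Q$ is isotropic. It is homogeneous under $\Spin(V)$ with stabiliser $\Spin(x^\perp)$, which is semisimple and simply connected. By Kneser's theorem and the Hasse principle \cite{PR}, its finite adelic points form one orbit, and so do its rational points in $\Omega$. The stabiliser has Tamagawa number one \cite{We}.

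Sum a test function over this rational orbit, integrate over $\Spin(V)(F)\backslash\Spin(V)(\A_F)$, and unfold. By strong approximation the result is
\[
 A(\mu)=c\,\Nm\mu^{n-1}\prod_{\mathfrak l}\alpha_{\mathfrak l}(\mu),
\]
with $c$ independent of $\mu$. Here $\alpha_{\mathfrak l}(\mu)$ is the volume of $\{x\in a+fM_{\mathfrak l}\mid Q(x)=\mu\}$ for $dx/dQ$, and $\Nm\mu^{n-1}$ is the factor by which $dx/dQ$ scales at the real places.

For $\mathfrak l\nmid f$ the standard formula for a unimodular lattice is
\[
 \alpha_{\mathfrak l}(\mu)=(1-\eta(\mathfrak l)\Nm\mathfrak l^{-n})\sum_{j=0}^{\mathrm{ord}_{\mathfrak l}\mu}\bigl(\eta(\mathfrak l)\Nm\mathfrak l^{1-n}\bigr)^j .
\]
For $\mathfrak l\mid f$ write $Q(a+fx)=1+2f(x_0+\frac f2Q(x))$. The map $x_0\mapsto x_0+\frac f2Q(x)$ is a measure-preserving bijection of $\cO_{\mathfrak l}$. So $\alpha_{\mathfrak l}$ is constant on $1+2f\cO_{\mathfrak l}$ and zero elsewhere. Hence
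\[
 A(\mu)=A(1)\sum_{\mathfrak a\mathfrak b=(\mu)}\eta(\mathfrak a)\Nm\mathfrak b^{n-1}
\]
if $\mu\in1+2f\cO_F$, and $A(\mu)=0$ otherwise. Note that $A(1)\geq1$. Now sum over $\mu$ modulo $U^2$ and use the orthogonality of characters.
\end{proof}

Define
\[
 Z_p(s)=c_0\sum_{\chi\text{ totally even}}L_{p,f}(s-n+1,\chi)L_{p,f}(s,\chi\eta\omega^{1-n}).
\]
If $k\geq 1$ and $k\equiv-n\bmod(p-1)$, then $L_f(1-k-n,\chi)=0$ unless $\chi$ is totally even. Therefore
\begin{equation}\label{eq:interp}
 Z_p(-k)=Z(-k)\qquad(k\ge1,\ k\equiv-n\bmod (p-1)).
\end{equation}
Only $\chi=1$ contributes a pole at $s=n$. By \eqref{eq:colmez}, with $c_1=c_0h_f\in\Qb^\times$,
\begin{equation}\label{eq:resZ}
\begin{aligned}
 \Res_{s=n}Z(s)&=c_1\Reg_\infty(F)\,L_f(n,\eta),\\
 \Res_{s=n}Z_p(s)&=c_1\Reg_p(F)\,L_{p,f}(n,\eta\omega^{1-n}).
\end{aligned}
\end{equation}

\section{Preliminaries for cone decompositions}\label{sc:prelim}

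\subsection{Chains of cones}
Lattice points on the walls must be counted exactly. For this we perturb the vertices, following an idea of Hill \cite{Hi}.

\begin{defn}
An \emph{inner vertex} is a triple $(v,w,i)$, where $v\in V\cap\Omega$, the vector $w\in V\otimes\R$ lies in no rational hyperplane, and the \emph{label} $i$ is a positive integer. An \emph{outer vertex} is a non-zero isotropic vector $v\in V\cap\overline\Omega$. A \emph{$j$-simplex} is a sequence of $j+1$ vertices such that the vectors $v$ are linearly independent over $\Q$, at most $d$ vertices are outer, and the inner vertices have distinct labels. Let $\mathscr C_\bullet$ be the complex of alternating $\Q$-chains of simplices, with boundary $\partial$.
\end{defn}

The group $\cG$ acts by $g(v,w,i)=(gv,gw,i)$. It acts freely on inner vertices, since $\ker(g-1)$ is rational. It therefore acts freely on the simplices having an inner vertex.

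Let $\sigma$ be an $(N-1)$-simplex with vectors $v_1,\dots,v_N$. Let $\sigma_\varepsilon$ be the open cone obtained by moving each inner vertex $(v,w,i)$ to $v+\varepsilon^iw$. For $x\in V\cap\Omega$, let $\one_\sigma(x)$ be the sign of $\det(v_1,\dots,v_N)$ if $x\in\sigma_\varepsilon$ for all small $\varepsilon>0$, and $0$ otherwise. We extend this linearly to chains.

\begin{lem}\label{lem:degree}
\begin{enumerate}[\upshape(1)]
\item The function $\one_\sigma$ vanishes outside the closed cone spanned by the $v_j$, and is constant on each of its open faces in $\Omega$.
\item Let $z$ be a possibly infinite $(N-1)$-cycle whose cones form a locally finite family in $\Omega$. Then $\one_z$ is constant. If $z$ is finite then $\one_z=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $x=\sum t_jv_j$ with all $t_j\ge0$. We shall use only simplices whose outer vertices lie on a single $F$-line, and we make this part of the definition of a simplex. As $x\in\Omega$, some inner vertex then has $t_j>0$. Among these let $(v_{j_0},w,i)$ have the least label. The coordinates of $x$ in the moved basis are $t_j-\varepsilon^it_{j_0}w_j+o(\varepsilon^i)$, where the coordinates $w_j$ of $w$ are all non-zero. For small $\varepsilon$ they are non-zero, with signs depending only on the face containing $x$.

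(2) Let $W$ be an open ball with closure in $\Omega$. Let $z_1$ be the finite part of $z$ whose closed cones meet $\overline W$. The cones of $\partial z_1$ miss $\overline W$, and still do after a small perturbation. The local degree of the perturbed $z_1$ is therefore constant on $W$ and independent of small $\varepsilon$. By the proof of (1), a given rational point lies on no perturbed wall for small $\varepsilon$, so this degree is $\one_z(x)$. As $\Omega$ is connected, $\one_z$ is constant. Finitely many polyhedral cones in $\overline\Omega$ cannot cover $\Omega$, which gives the last assertion.
\end{proof}

\subsection{Complex zeta functions}
Let $\mathscr T$ be the space of locally constant, compactly supported $\Qb$-valued functions on $V\otimes\A^{(p)}$, where $\A^{(p)}$ is the ring of finite ad\`eles of $\Q$ away from $p$. We regard $\phi\in\mathscr T$ as a function on $V$ by restricting it and multiplying by the characteristic function of $a+\fM$. It is then periodic and supported on a lattice. Let $m(\phi)$ be its mean per unit volume.

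We say that $\phi$ is \emph{null along $v$} if $\int_{\A^{(p)}}\phi(x+tv)\,dt=0$ for all $x$. This holds if the integral over $\Q_q$ vanishes for one prime $q\ne p$, and it implies $m(\phi)=0$. For an $(N-1)$-simplex $\sigma$, we call $\sigma\otimes\phi$
\begin{itemize}
\item \emph{admissible} if $\phi$ is null along every outer vertex;
\item \emph{good} if it is admissible and every inner vertex has a good vector;
\item \emph{regular} if $\phi$ is null along every vertex.
\end{itemize}
The same words apply to linear combinations of such terms.

Rescale the $v_i$ by positive rationals so that $v_i\in\fM$ and, away from $p$, the lattice they span contains the support of $\phi$. By Lemma~\ref{lem:degree}(1) and finite Fourier expansion, the generating series $\sum_x\one_\sigma(x)\phi(x)[x]$ is a finite linear combination of terms
\begin{equation}\label{eq:term}
 [y]\prod_{i\in J}(1-\zeta_i[v_i])^{-1}.
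\end{equation}
Here $y\in a+\fM$ lies in the open face spanned by $\{v_i\}_{i\in J}$, and the $\zeta_i$ are roots of unity of order prime to $p$. If $\phi$ is null along $v_i$ then $\zeta_i\ne1$. The coefficients of the terms with $|J|=N$ and all $\zeta_i=1$ add up to $m(\phi)\det(v_1,\dots,v_N)$.

Put $\zeta_\infty(\sigma\otimes\phi,s)=\sum_{x\in V\cap\Omega}\one_\sigma(x)\phi(x)P(x)^{-s}$. For vectors $v_1,\dots,v_N\in\Omega$ put
\begin{equation}\label{eq:vol}
 \vol_\infty(v_1,\dots,v_N)=\det(v_1,\dots,v_N)\int_\triangle P\Bigl(\sum t_iv_i\Bigr)^{-n}dt_1\cdots dt_{N-1},
\end{equation}
where $\triangle=\{t_i\ge0,\ \sum t_i=1\}$. This is the integral over a simplex in $\Omega/\R_{>0}$ of the form $\alpha$ obtained by contracting $dx/P^n$ with the Euler vector field. Hence $\vol_\infty$ is a cocycle, it is unchanged by rescaling a vector, and it is invariant under $\mathbf G(\R)^0$.

Let $T_v$ denote translation by $v$. For $\zeta\ne1$ the operator $1-\zeta T_v$ is invertible on polynomials.

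\begin{prop}\label{prop:complex}
The series $\zeta_\infty(\sigma\otimes\phi,s)$ converges for $\Re s>2n$.
\begin{enumerate}[\upshape(1)]
\item If $\sigma\otimes\phi$ is regular, it is entire. At $s=-k$, with $k\geq0$ an integer, the term \eqref{eq:term} contributes $\bigl(\prod_{i\in J}(1-\zeta_iT_{v_i})^{-1}P^k\bigr)(y)$.
\item If $\sigma\otimes\phi$ is admissible, it continues to $\Re s>n$, and
\[
 \lim_{s\downarrow n}(s-n)\zeta_\infty(\sigma\otimes\phi,s)=\frac{m(\phi)}{2d}\vol_\infty(\sigma).
\]
The right side is read as $0$ if $\sigma$ has an outer vertex.
\end{enumerate}
\end{prop}

\begin{proof}
The polynomial $P(\sum_{i\in J}t_iv_i)$ has non-negative coefficients, and in \eqref{eq:term} the $t_i$ are bounded away from zero. The face has an inner vertex, so $P\gg(\sum t_i)^d$. This gives convergence. Positivity of the coefficients also gives
\[
 |\partial_t^{\mathbf j}P^{-s}|\ll P^{-\Re s}\prod t_i^{-j_i},
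\]
locally uniformly in $s$. For $\zeta\ne1$, summation by parts is the identity
\[
 \frac1{1-\zeta T}=\sum_{j<j_0}\frac{\zeta^j(T-1)^j}{(1-\zeta)^{j+1}}
 +\frac{\zeta^{j_0}(T-1)^{j_0}}{(1-\zeta)^{j_0}}\cdot\frac1{1-\zeta T}.
\]
In (1), apply it in every direction. For large $j_0$ the resulting series converge on any given compact set, and at $s=-k$ the remainders vanish.

In (2), suppose first that there is an outer vertex, and apply the identity with $j_0=2$ in the outer directions. The remaining sum runs over at most $N-1$ inner directions, and $P\gg(\sum_{\text{inner}}t_i)^{2d}$. It converges for $2d\,\Re s>N-1$, so there is no pole at $n$. If all vertices are inner, then $P\asymp(\sum t_i)^{2d}$. The claim then follows by comparing the sum with the integral in polar coordinates.
\end{proof}

\subsection{$p$-adic zeta functions}
Let $s\in\cO_{\C_p}$. Let $\mathscr A$ be the algebra of power series over $\C_p$ in $\tau=p/\lambda$ and $X=x'/\lambda$ which converge on the open unit polydisc. It carries the Gauss norms of radius $\varrho$, for $|p|\le\varrho<1$. Put
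\[
 \mathscr S_j=\lambda^{j-2ds}\mathscr A,\qquad \mathscr S=\bigcup_{j\ge0}\mathscr S_j .
\]
Elements of $\mathscr S$ can be evaluated on $a+\fM$, and $\cU$ acts on $\mathscr S$ by substitution. We have $P^{-s}=\lambda^{-2ds}P(1,X)^{-s}\in\mathscr S_0$.

For $v=(v_0,v')\in\fM$, the derivative $\partial_v$ acts on $\mathscr S_j\cong\mathscr A$ as
\[
 \frac\tau p\bigl(v_0(j-2ds-\tau\partial_\tau-X\cdot\partial_X)+v'\cdot\partial_X\bigr),
\]
which has norm at most $|p|$ for each Gauss norm. Hence $T_v=\exp\partial_v$ acts on $\mathscr S_j$, and $T_v-1=\partial_vU_v$ with $U_v=1+\partial_v/2+\cdots$ invertible. If $\zeta\ne1$ has order prime to $p$, then $1-\zeta T_v$ is invertible on $\mathscr S_j$ by the geometric series in $T_v-1$.

Now let $v$ be good, and centre the coordinate $X$ at $v'/v_0$. The map $\partial_v\colon\mathscr S_j\to\mathscr S_{j-1}$ then multiplies the coefficient of each monomial of total degree $i$ in $(\tau,X)$ by
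\begin{equation}\label{eq:eigen}
 v_0(j-2ds-i).
\end{equation}
So if $s\notin\Z_p$, both $\partial_v$ and $1-T_v$ are bijective on $\mathscr S$.

\begin{defn}
Let $\sigma\otimes\phi$ be good and $s\in\cO_{\C_p}\setminus\Z_p$. Define $\zeta_p(\sigma\otimes\phi,s)$ by letting the term \eqref{eq:term} contribute $\bigl(\prod_{i\in J}(1-\zeta_iT_{v_i})^{-1}P^{-s}\bigr)(y)$.
\end{defn}

Equivalently, $\mathscr S$ is a module over a localisation of the group ring $\Qb[V\cap\fM]$. We apply to $P^{-s}$ the element of this localisation whose expansion is $\sum\one_\sigma(x)\phi(x)[x-a]$, and evaluate at $a$. Two properties follow.
\begin{enumerate}[(P1)]
\item The value $\zeta_p(\sum\sigma_i\otimes\phi_i,s)$ depends only on the function $\sum\one_{\sigma_i}\phi_i$ on $V$.
\item Translating this function by $g$ multiplies $\zeta_p$ by $\nu(g)^{-s}$. Here $g$ is an element of $\cG$ or the scalar $\ell$.
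\end{enumerate}
The same properties plainly hold for $\zeta_\infty$.

Expand \eqref{eq:vol} in powers of the $v_i-a$. The integral of a monomial of degree $j$ over $\triangle$ has $p$-adic valuation at least $-O(\log j)$, so the series converges for $v_i\in a+p\Z_p^N$. Call its sum $\vol_p$. The cocycle relation and the invariance under rescaling are identities of power series, so they hold for $\vol_p$. Thus $\vol_p$ extends by rescaling to a cocycle on all good vectors. It is $\cU$-invariant by \eqref{eq:vol}.

Because of \eqref{eq:eigen}, the zeta function of a single cone need not be meromorphic near $n$. We therefore approach $n$ from outside $\Z_p$. Fix a unit $\iota\in\cO_{\C_p}$ whose residue is not in $\mathbb F_p$, and let $\lim'$ denote the limit along $s=n+p^e\iota$ as $e\to\infty$.

\begin{prop}\label{prop:padic}
Let $\sigma\otimes\phi$ be good.
\begin{enumerate}[\upshape(1)]
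\item If it is regular, then $\zeta_p(\sigma\otimes\phi,s)$ extends continuously to $\cO_{\C_p}$, and it agrees with $\zeta_\infty(\sigma\otimes\phi,s)$ at the integers $s\le0$.
\item With the convention of Proposition~\ref{prop:complex},
\[
 {\lim}'\,(s-n)\zeta_p(\sigma\otimes\phi,s)=\frac{m(\phi)}{2d}\vol_p(\sigma).
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) Only geometric series in the $T_{v_i}-1$ occur, and they converge uniformly in $s$. At $s=-k$ they terminate and give the value in Proposition~\ref{prop:complex}(1).

(2) In a term \eqref{eq:term}, each factor with $\zeta_i=1$ is $-U_{v_i}^{-1}\partial_{v_i}^{-1}$. The $j$-th inverse derivative maps $\mathscr S_{j-1}$ to $\mathscr S_j$. Up to $v_0$, it divides by $j-N-i-2d(s-n)$. Along our sequence this number has absolute value
\[
 \max\bigl(|j-N-i|,\ |2d(s-n)|\bigr),
\]
which is at least $1/(N+i)$ unless $j=N$ and $i=0$. So for $j<N$ these operators on $\mathscr A$ are equicontinuous and converge pointwise. The same holds for $j=N$ after multiplication by $s-n$, and the limit operator then takes values in the constants. All other factors also converge, and $U_v^{-1}$ fixes the constants. Hence only the terms with $|J|=N$ and all $\zeta_i=1$ contribute. It remains to show, for good vectors with $\lambda(v_i)=1$ and for $H\in\mathscr A$ independent of $\tau$, that
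\[
 {\lim}'\,(s-n)\prod_{i=1}^N(-\partial_{v_i})^{-1}\bigl(\lambda^{-2ds}H(X)\bigr)
 =\frac1{2d}\int_\triangle H\Bigl(\sum t_ix'(v_i)\Bigr)dt .
\]
By equicontinuity we may take $H$ to be a polynomial. The iterated primitive is then $\lambda^{N-2ds}$ times a polynomial in $X$ whose coefficients are universal rational functions of $s$. So the identity may be checked over $\R$. There, for $s>n$, the primitive is the integral of $\lambda^{-2ds}H$ over $x+\sum\R_{>0}v_i$ with respect to $dt_1\cdots dt_N$. Polar coordinates give the stated residue.
\end{proof}

\section{Construction of the cycle}\label{sc:cycle}

Let $\mathscr R$ be the ring of Dirichlet polynomials spanned by the $\nu(g)^{-s}$, $g\in\cG$, and write $g\phi=\phi\circ g^{-1}$. Let $\mathscr D_\bullet$ be the quotient of $\mathscr C_\bullet\otimes\mathscr T\otimes\mathscr R$ by the relations
\[
 g\sigma\otimes g\phi=\nu(g)^{-s}\,\sigma\otimes\phi\qquad(g\in\cG).
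\]
By (P2) and the freeness of the action, $\zeta_\infty$ is defined on $\mathscr D_{N-1}$, and $\zeta_p$ is defined on its good elements. Let $\phi_0\in\mathscr T$ give the characteristic function of $a+fM$. We shall construct an admissible cycle whose complex zeta function is an explicit multiple of $Z(s)$.

\subsection{The fundamental chain}
We use reduction theory for self-adjoint homogeneous cones \cite[Chapter~II]{AMRT}. The union of $\Omega$ and its rational boundary components has a $\Gamma$-invariant decomposition into rational polyhedral cones, finite in number modulo $\Gamma$. Moreover, the $\Gamma$-translates of any rational polyhedral cone in $\overline\Omega$ are locally finite in $\Omega$.

The non-zero rational boundary components correspond to the isotropic $F$-lines $\fc\subset V$, which we call cusps. Take the barycentric subdivision, the barycentre of a cone being the sum of its primitive generators in $M$. A barycentre is isotropic only if its cone lies in a cusp, so the isotropic vertices of any simplex lie in one cusp. Label the other barycentres by the dimensions of their cones, and choose vectors $w$ for them $\Gamma$-equivariantly. The sum of the positively oriented top simplices is a $\Gamma$-invariant cycle
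\[
 z=z_0+\sum_\fc z_\fc ,
\]
where $z_0$ has only inner vertices and $z_\fc$ collects the simplices with a vertex in $\fc$. By Lemma~\ref{lem:degree} we have $\one_z=1$. The chain $b_\fc=\partial z_\fc$ has only inner vertices.

\subsection{Smoothing at the cusps}
The chain $z_\fc\otimes\phi_0$ is not admissible, and we have to modify it. For each $\fc$ in a finite set of representatives modulo $\Gamma$, choose isotropic vectors $e\in\fc$ and $e'$ in $V\cap\overline\Omega$ with $2B(e,e')=1$. Write $x=ue+y+te'$ with $y\in V_0=\{e,e'\}^\perp$, so that $Q(x)=ut+Q(y)$. The unipotent radical of the stabiliser of $\fc$ consists of the maps
\[
 \mathbf n_b(u,y,t)=(u-2B(b,y)-tQ(b),\ y+tb,\ t)\qquad(b\in V_0).
\]
Since $V_0$ is totally definite, the stabiliser $\Gamma_\fc$ is commensurable with the semidirect product of a lattice in $V_0$ and two copies of $\cO_F^\times$. So it is torsion-free and virtually polycyclic, of Hirsch length $(2n-2)d+2(d-1)=N-2$.

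By Chebotarev's theorem there is a prime $\fq=(\varpi)$ of $F$ of degree one, with arbitrarily large norm $q$, such that $\varpi$ is totally positive and congruent to $1$ modulo any given integer. For each representative $\fc$ put
\[
 h_1(u,y,t)=(\varpi u,y,\varpi^{-1}t),\qquad h_2=\varpi h_1,\qquad
 \theta=(1-qh_1)(1-q^{2n}h_2).
\]
We choose $\fq$ so that the following hold for all the representatives:
\begin{itemize}
\item $h_1,h_2\in\cG$, and they fix every local factor of $\phi_0$ except the one at $\fq$;
\item $q\nmid f\ell$, and $M_\fq=\cO_\fq e\oplus M_0\oplus\cO_\fq e'$ for a lattice $M_0\subset V_0\otimes F_\fq$;
\item the $b$ with $\mathbf n_b\in\Gamma_\fc$ are dense in $M_0$;
\item every outer vertex of $z_\fc$ generates $\cO_\fq e$.
\end{itemize}

\begin{lem}\label{lem:null}
The average $\phi_\fc$ of the $\Gamma_\fc$-translates of $\theta\phi_0$ has zero integral along $\Q_qv$, for every outer vertex $v$ of $z_\fc$.
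\end{lem}

\begin{proof}
The factor of $\theta\phi_0$ at $\fq$ is supported in $\cO_\fq\times M_0\times\varpi^{-1}\cO_\fq$. Its integral over $u$ is
\[
 -\bigl(\one_{M_0}-q^{2n-2}\one_{\varpi M_0}\bigr)(y)\,\one_{\varpi^{-1}\cO_\fq^\times}(t).
\]
The maps $\mathbf n_b$ with $b\in\varpi M_0$ preserve the above box. For $t\in\varpi^{-1}\cO_\fq^\times$ they translate $y$ by all of $M_0$. So the average of this factor over them has zero integral on each coset of $\cO_\fq e$. Further averaging over $\Gamma_\fc$ preserves this property. Finally $\Z_qv=\cO_\fq e$ at $\fq$, while the factors at the other primes above $q$ are invariant under $\Z_qv$.
\end{proof}

\begin{lem}\label{lem:collar}
For $g\in\{1,h_1,h_2,h_1h_2\}$ there is a chain $y_{\fc,g}$ with only inner vertices, invariant under a subgroup of finite index in $\Gamma_\fc$ and finite modulo it, such that
\[
 \partial y_{\fc,g}=g^{-1}b_\fc-b_\fc,\qquad
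 \one_{y_{\fc,g}}=\one_{g^{-1}z_\fc}-\one_{z_\fc}.
\]
\end{lem}

\begin{proof}
Put $\Delta=\Gamma_\fc\cap g^{-1}\Gamma_\fc g$. The augmented complex of chains with only inner vertices is $\Q[\Delta]$-free in non-negative degrees. It is exact in degrees at most $N-2$, as one sees by coning from a generic vertex with a new label. Hence its coinvariants compute $H_{N-2}(\Delta,\Q)$. This space has dimension at most one, because $\Delta$ is a Poincar\'e duality group of dimension $N-2$. So there is a relation
\[
 c\,g^{-1}b_\fc-c'\,b_\fc=\partial y,\qquad(c,c')\ne(0,0),
\]
with $y$ invariant under $\Delta$ and finite modulo it. By Lemma~\ref{lem:degree}, the function $c\one_{g^{-1}z_\fc}-c'\one_{z_\fc}-\one_y$ is constant.

Consider the $\Gamma_\fc$-invariant function $\hgt(x)=P(x)/\Nm t(x)^2$, which $g$ multiplies by a constant. On the cones of $y$ it is bounded above and away from zero. On those of $z_\fc$ it is bounded away from zero, since adding an outer vertex increases $P$ and fixes $t$. Evaluating at a point of small height shows that our constant is $0$.

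Next, $\hgt$ is bounded above on the simplices of $z$ with no vertex in $\fc$. Indeed, the values $t(v_i)$ at their vertices are totally positive elements of a fixed fractional ideal, so $\Nm t(\sum t_iv_i)\gg(\max t_i)^d$. On the other hand $P(\sum t_iv_i)$ is one of finitely many forms of degree $2d$. Since $\one_z=1$, at a point of large height we get $\one_{z_\fc}=\one_{g^{-1}z_\fc}=1$ and $\one_y=0$. Hence $c=c'$, and we take $y_{\fc,g}=y/c$.
\end{proof}

Suppose that a chain $y$ and a function $\phi$ are invariant under a subgroup $\Delta$ of finite index in $\Gamma_\fc$, with $y$ finite modulo $\Delta$. Define
\[
 \langle y,\phi\rangle=(\Gamma_\fc:\Delta)^{-1}\,(y\bmod\Delta)\otimes\phi\in\mathscr D_\bullet ,
\]
where $y\bmod\Delta$ is the sum over representatives of the orbits. This is independent of $\Delta$ and commutes with $\partial$.

We have $h_i\mathbf n_bh_i^{-1}=\mathbf n_{\varpi b}$, so conjugation by $h_i$ multiplies the index of a sufficiently small $\Delta$ by $q^{2n-2}$. Also $\nu(h_1)=1$ and $\nu(h_2)=q^2$. Therefore
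\[
 \langle y,h_1\phi\rangle=q^{2-2n}\langle h_1^{-1}y,\phi\rangle,\qquad
 \langle y,h_2\phi\rangle=q^{2-2n-2s}\langle h_2^{-1}y,\phi\rangle .
\]
Define $e_g\in\mathscr R$ by $\sum_ge_g\,g=(1-q^{3-2n}h_1)(1-q^{2-2s}h_2)$. We obtain
\begin{equation}\label{eq:theta}
 \langle z_\fc,\phi_\fc\rangle=\langle z_\fc,\theta\phi_0\rangle=\sum_ge_g\langle g^{-1}z_\fc,\phi_0\rangle .
\end{equation}
Put $\mathcal E(s)=\sum_ge_g=(1-q^{3-2n})(1-q^{2-2s})$, and note that $\mathcal E(n)\ne0$.

\begin{prop}\label{prop:cycle}
The element
\[
 \Xi_0=\mathcal E(s)\,(z_0\bmod\Gamma)\otimes\phi_0+
 \sum_{\fc\bmod\Gamma}\Bigl(\langle z_\fc,\phi_\fc\rangle-\sum_ge_g\langle y_{\fc,g},\phi_0\rangle\Bigr)
\]
is an admissible cycle in $\mathscr D_{N-1}$, and $\zeta_\infty(\Xi_0,s)=\mathcal E(s)Z(s)$.
\end{prop}

\begin{proof}
Admissibility is Lemma~\ref{lem:null}. By \eqref{eq:theta} and Lemma~\ref{lem:collar}, the summand for $\fc$ has the same boundary and the same complex zeta function as $\mathcal E(s)\langle z_\fc,\phi_0\rangle$. The claims follow from $\partial z=0$ and $\one_z=1$.
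\end{proof}

\subsection{Moving the inner vertices}

\begin{lem}\label{lem:move}
Let $\Xi\in\mathscr D_{N-1}$ be an admissible cycle. Let $Y\subset V\cap\Omega$ be a $\cG$-stable set which is not contained in finitely many hyperplanes. Then there is an admissible cycle $\Xi'$, obtained from $\Xi$ by changing only inner vertices, whose inner vertices have their vectors in $Y$. It differs from $\Xi$ by the image of a cycle of $\mathscr C_{N-1}\otimes\mathscr T\otimes\mathscr R$, and $\zeta_\infty(\Xi')=\zeta_\infty(\Xi)$. If $\Xi$ is good and $Y$ consists of good vectors, then also $\zeta_p(\Xi')=\zeta_p(\Xi)$.
\end{lem}

\begin{proof}
We treat the finitely many orbits of inner vertices one at a time. Let $\mathbf v$ be an inner vertex. Since labels are distinct, a simplex has at most one vertex in $\cG\mathbf v$. So we can write
\[
 \Xi=\sum_j[\mathbf v,\tau_j]\otimes\phi_j+\Xi'',
\]
with $\phi_j\in\mathscr T\otimes\mathscr R$, where $\Xi''$ and the $\tau_j$ do not involve $\cG\mathbf v$. As $\mathbf v$ has trivial stabiliser, $\partial\Xi=0$ implies $\sum\partial\tau_j\otimes\phi_j=0$ already in $\mathscr C_{N-3}\otimes\mathscr T\otimes\mathscr R$.

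Choose $\mathbf v'$ with a new label and with vector in $Y$ outside the spans of the $\tau_j$, and replace $\mathbf v$ by $\mathbf v'$. The difference $\sum([\mathbf v,\tau_j]-[\mathbf v',\tau_j])\otimes\phi_j$ is a finite cycle. Its associated function on $V$ vanishes by Lemma~\ref{lem:degree}(2). Now apply (P1).
\end{proof}

We apply the lemma to $\Xi_0$ and the set of all good vectors in $V\cap\Omega$, and denote the resulting good cycle by $\Xi$.

\section{Calculation of the residues}\label{sc:res}

We have $m(g\phi)=\nu(g)^{-n}m(\phi)$. So putting $s=n$ and replacing $\phi$ by $m(\phi)$ defines a chain map from $\mathscr D_\bullet$ to the $\cG$-coinvariants of $\mathscr C_\bullet\otimes\Qb$. The image of $\Xi$ is a rational cycle which involves only inner vertices. The complex of all tuples of inner vertices is a free resolution of $\Q$ over $\Q[\cG]$, so this cycle defines a class
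\[
 \mathfrak w\in H_{N-1}(\cG,\Q).
\]
By Lemma~\ref{lem:move}, $\Xi_0$ defines the same class. Let $[\vol_*]\in H^{N-1}(\cG,\C_*)$ be the class of $(g_1,\dots,g_N)\mapsto\vol_*(g_1a,\dots,g_Na)$.

\begin{thm}\label{thm:res}
We have
\[
 \mathcal E(n)\Res_{s=n}Z(s)=\frac{[\vol_\infty](\mathfrak w)}{2d},\qquad
 \mathcal E(n)\Res_{s=n}Z_p(s)=\frac{[\vol_p](\mathfrak w)}{2d}.
\]
\end{thm}

\begin{proof}
The first formula follows from Propositions~\ref{prop:complex}(2) and~\ref{prop:cycle}.

For a character $\vartheta$ of $M/\ell M$, let $\Xi_\vartheta$ be obtained from $\Xi$ by multiplying every test function by $\vartheta$. It is a cycle because $\cG$ acts trivially on $M/\ell M$. It is good because the vanishing in Lemma~\ref{lem:null} takes place at $q\ne\ell$.

Each test function $\phi$ in $\Xi$ is a combination of $\cG$-translates of $\phi_0$. Since $\ell\equiv1\bmod f$, it satisfies $\sum_\vartheta\vartheta(x)\phi(x)=\ell^N\phi(x/\ell)$. Cones are invariant under scalars, so (P2) gives
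\begin{equation}\label{eq:smooth}
 \sum_{\vartheta\ne1}\zeta_*(\Xi_\vartheta,s)=(\ell^{2d(n-s)}-1)\,\zeta_*(\Xi,s).
\end{equation}

For $\vartheta\ne1$, apply Lemma~\ref{lem:move} to $\Xi_\vartheta$ and the set of good $v\in V\cap\Omega$ which lie in $M\otimes\Z_\ell$ and have $\vartheta(v)\ne1$. By weak approximation this set is dense in $\Omega$. The resulting cycle is good and regular, and has the same two zeta functions. By Proposition~\ref{prop:padic}(1), the left side of \eqref{eq:smooth} for $*=p$ therefore extends to a continuous function $\Phi$ on $\cO_{\C_p}$, with
\[
 \Phi(-k)=(\ell^{2d(n+k)}-1)\,\mathcal E(-k)Z(-k)\qquad(k\ge0).
\]
By \eqref{eq:interp} and density, $\Phi(s)=(\ell^{2d(n-s)}-1)\mathcal E(s)Z_p(s)$ for $s\in\Z_p\setminus\{1,n\}$. Now compute $\Phi(n)$ in two ways, along $\Z_p$ and along the sequence defining $\lim'$. Since $\log_p\ell\ne0$, we get
\[
 \mathcal E(n)\Res_{s=n}Z_p(s)={\lim}'\,(s-n)\zeta_p(\Xi,s).
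\]
Proposition~\ref{prop:padic}(2) now gives the second formula.
\end{proof}

\section{Translation into regulators}\label{sc:trans}

\subsection{A class with values in $K$-theory}
The Hodge star operator on $\bigwedge_F^nV$ has square $(-1)^{n-1}\delta$. Its two eigenspaces are representations $\rho_\pm$ of $\SO(V)$ defined over $E$. They are conjugate to each other if $E\ne F$.

The images $\rho_\pm(\cG)$ are $p$-adically bounded, so they preserve lattices over $\cO_E\otimes\Z_{(p)}$. Composing with the projection onto indecomposables gives two maps $H_{2n-1}(\cG,\Q)\to K_{2n-1}(E)_\Q$. Their difference is a class
\[
 \mathbf k\in H^{2n-1}(\cG,K_\eta),
\]
where $K_\eta$ is the $\eta$-part of $K_{2n-1}(E)_\Q$, of dimension $d$. This is a variant of the construction with half-spin representations in \cite{Go}. Extend each $\sigma_i$ to $E$. Then $R_*(n,\eta)$ is the determinant of the $d$ linear forms $r_*\sigma_i$ on $K_\eta$.

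Let $\epsilon\in H^{2n-1}(\mathfrak{so}(V),F)$ be the pull-back of an invariant volume form on the quadric $Q=1$ under $g\mapsto ga$.

\begin{lem}\label{lem:euler}
There is $\gamma\in E^\times$ such that $\rho_+^*\pi_n-\rho_-^*\pi_n=\gamma\epsilon$. For both values of $*$, the class $r_*\sigma_i\mathbf k$ is the restriction of a continuous (resp.\ locally analytic) class whose image under $D$ is $\sigma_i(\gamma\epsilon)$.
\end{lem}

\begin{proof}
The primitive classes of $\mathfrak{so}_{2n}$ which change sign under a reflection form a line. It is spanned by $\epsilon$, which transgresses to the Pfaffian. A reflection exchanges $\rho_+$ and $\rho_-$, so $\rho_+^*\pi_n-\rho_-^*\pi_n$ lies on this line. The difference of the two characters is $\pm\prod_{j=1}^n(e^{x_j}-e^{-x_j})$. Its term of degree $n$ is a non-zero multiple of the Pfaffian, so $\gamma\ne0$.

The second assertion is now clear for $*=p$. For $*=\infty$, note that complex conjugation fixes $\rho_\pm$ when $n$ is odd and exchanges them when $n$ is even. In both cases $\rho_+^*-\rho_-^*$ takes the same value on $(-1)^{n-1}\overline\pi_n$ as on $\pi_n$.
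\end{proof}

The map $D$ is injective for $\cU$. It is also injective for $\mathbf G(\R)^0$, whose continuous cohomology is the exterior algebra on the logarithms of the scalars and the hyperbolic volume classes. In particular, $r_\infty\sigma_i\mathbf k$ is a non-zero multiple of the hyperbolic volume class at $\sigma_i$.

Let $\boldsymbol\beta\in H^1(\cG,F^\times\otimes\Q)$ be the homomorphism $(\beta,g_1)\mapsto\beta$. The cocycles $\vol_\infty$ and $\vol_p$ are given by the same power series. So for both of them $D$ yields the pull-back of the form $\alpha$ to the Lie algebra of $\mathbf G$. Over $\Qb$, the pull-back of $dx/P^n$ is a non-zero multiple of $\bigwedge_i(d\log\sigma_i\beta\wedge\sigma_i\epsilon)$. Contract with the Euler field, and use Lemma~\ref{lem:euler} and the injectivity of $D$. We obtain
\begin{equation}\label{eq:cup}
 [\vol_*]=c_2\Bigl(\sum_{i=1}^d(-1)^i\bigcup_{j\ne i}\log_*\sigma_j\boldsymbol\beta\Bigr)\cup\bigcup_{i=1}^dr_*\sigma_i\mathbf k ,
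\end{equation}
with a constant $c_2\in\Qb^\times$ independent of $*$.

\subsection{End of the proof}
Put
\[
 W=(\boldsymbol\beta^{\,d-1}\cup\mathbf k^d)(\mathfrak w)\in
 \textstyle\bigwedge^{d-1}(F^\times\otimes\Q)\otimes\bigwedge^dK_\eta .
\]
We must check that the auxiliary element $\varpi$ does not appear in $W$.

\begin{lem}\label{lem:units}
The element $W$ lies in the line $\bigwedge^{d-1}(\cO_F^\times\otimes\Q)\otimes\bigwedge^dK_\eta$.
\end{lem}

\begin{proof}
We may assume $d\ge2$. Let $\Pi_\fc$ be the group generated by $\Gamma_\fc$, $h_1$ and $h_2$. In the proof of Proposition~\ref{prop:cycle}, the boundary of the first term of $\Xi_0$ is computed modulo $\Gamma$, and that of the summand for $\fc$ modulo $\Pi_\fc$. They cancel along the cycles $b_\fc\bmod\Gamma_\fc$. Hence $\mathfrak w$ comes from the homology of the double mapping cylinder of
\[
 B\Gamma\longleftarrow\coprod_\fc B\Gamma_\fc\longrightarrow\coprod_\fc B\Pi_\fc .
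\]

The group $\Pi_\fc$ is virtually solvable, hence amenable. The hyperbolic volume classes are bounded, so they vanish on it. By Borel's theorem the forms $r_\infty\sigma_i$ have no common kernel on $K_\eta$. Therefore $\mathbf k$ vanishes on $\Pi_\fc$.

Let $\mu$ be any linear form on $F^\times\otimes\Q$ which kills the units. Then $\mu\boldsymbol\beta$ vanishes on $\Gamma$. The cylinder is thus the union of two open sets, with $\mu\boldsymbol\beta$ vanishing on one and $\mathbf k$ on the other. So $\mu\boldsymbol\beta\cup\mathbf k$ vanishes on the cylinder, and the contraction of $W$ with $\mu$ is zero. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
By \eqref{eq:cup} and Lemma~\ref{lem:units} there is $c_3\in\Qb$, independent of $*$, such that
\[
 [\vol_*](\mathfrak w)=c_3\Reg_*(F)\,R_*(n,\eta).
\]
Combine this with \eqref{eq:resZ} and Theorem~\ref{thm:res}, and put $c_4=c_3/(2d\,c_1\mathcal E(n))$. We get
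\begin{align*}
 \Reg_\infty(F)\,L_f(n,\eta)&=c_4\Reg_\infty(F)\,R_\infty(n,\eta),\\
 \Reg_p(F)\,L_{p,f}(n,\eta\omega^{1-n})&=c_4\Reg_p(F)\,R_p(n,\eta).
\end{align*}
The left side of the first equation is non-zero. Hence $L_f(n,\eta)/R_\infty(n,\eta)=c_4\in\Qb^\times$, and the second equation is the required formula.
\end{proof}

\begin{rem}
If $\Reg_p(F)=0$, both sides of the $p$-adic formula in Theorem~\ref{thm:res} vanish. The cycle $\mathfrak w$ then gives no information about $L_{p,\Sigma}(n,\eta\omega^{1-n})$. Removing the factor $\Reg_p$ from Theorem~\ref{thm:main} would thus require either Leopoldt's conjecture or a different method.
\end{rem}

\end{document}
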